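\documentclass{article}
\usepackage[a4paper, margin=1.2in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\ep}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\pl}{\operatorname{poly}\lambda}
\newcommand{\plog}{\operatorname{polylog}n}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{A PTAS for Vehicle Routing with Arbitrary Capacity\\ in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In {\sc Capacitated Vehicle Routing}, clients in a graph must be served by tours from a depot, at most $Q$ clients per tour, at minimum total length. We give a randomized polynomial-time approximation scheme (PTAS) for graphs that exclude any fixed minor. The capacity $Q$ is part of the input and is never exceeded. Earlier polynomial-time schemes for these graphs need $Q$ to be bounded, and the best published scheme for arbitrary $Q$ takes quasipolynomial time. The proof combines a separator across which traffic can be described with a constant number of bits per portal, an embedding of width polynomial in $\log\log n$, and short precomputed lists of the vehicle loads that matter.
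\end{abstract}

\section{Introduction}

An instance of {\sc Capacitated Vehicle Routing} consists of an undirected graph with nonnegative edge-lengths, a \emph{depot} $r$, a set $S$ of \emph{clients} located at vertices, and a \emph{capacity} $Q$. A solution is a collection of closed walks through $r$, called \emph{tours}, in which every client is served by a tour that passes it and no tour serves more than $Q$ clients. Its \emph{cost} is its total length.

Becker, Klein, and Schild~\cite{BKS} gave a PTAS for planar graphs and constant $Q$, and asked whether one exists for unbounded $Q$. We remove the bound on $Q$ and replace planarity by the exclusion of an arbitrary fixed minor. As in their work, we embed the input in a host graph with a tree structure and run a dynamic program there. Our host graph keeps certain regions of small diameter intact, and a second dynamic program handles these regions.

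\subsection{Related Work}

\subsubsection*{Capacitated Vehicle Routing}
In general metrics the problem has a constant-factor approximation~\cite{HR} and is APX-hard already for $Q=3$~\cite{Asano}. For bounded $Q$, Cohen-Addad, Filtser, Klein, and Le~\cite{CFKL} gave an efficient PTAS for planar and bounded-genus graphs, and Filtser and Le~\cite{FL} extended this to minor-free graphs.

For arbitrary $Q$, Mathieu and Zhou~\cite{MZ} gave a PTAS for trees. Quasipolynomial-time schemes were given by Jayaprakash and Salavatipour~\cite{JS} for bounded treewidth, and by Cohen-Addad, Le, Pilipczuk, and Pilipczuk~\cite{CLPP} for minor-free graphs. The latter is the closest earlier result to ours. In the Euclidean setting, the quasipolynomial-time scheme of Das and Mathieu~\cite{DM} was improved to time $n^{O(\log\log n)}$ by Sitters~\cite{Sitters}, and Friggstad, Grandoni, Mousavi, Ren, and Salavatipour~\cite{FGMRS} recently obtained a PTAS.

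\subsubsection*{Metric embeddings}
The scheme of~\cite{CLPP} rests on an embedding into polylogarithmic treewidth with expected distortion $1+\ep$. Le~\cite{Le} recently achieved the optimal treewidth $O(\log n/\ep)$. This gives a PTAS for problems whose dynamic programs store $O(1)$ bits per vertex of a bag. It does not directly apply here, because the number of vehicles passing a vertex, and the load of each, take $\log n$ bits to write down. We use two ideas from Le's proof: measuring distance relative to the radius at which a ball holds a fixed share of the traffic, and passing from known to unknown traffic by the minimax principle. Other borrowed techniques are credited where they appear.

\subsection{Main Contributions}

\begin{theorem}\label{thm:main}
For every $h$ and every $\ep>0$, there is a randomized polynomial-time algorithm that, given an instance of {\sc Capacitated Vehicle Routing} on a $K_h$-minor-free graph, with $Q$ part of the input, returns a feasible solution. With probability at least $1/2$, its cost is at most $1+\ep$ times optimal.
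\end{theorem}

The theorem covers every minor-closed class except the class of all graphs, where the problem is APX-hard. Clients may share a vertex, so it covers polynomially bounded divisible demands. It also covers any number of depots if a vehicle may start at one depot and finish at another: join a new vertex to all depots by edges of length zero, which leaves the graph $K_{h+1}$-minor-free.

Three obstacles have to be overcome. First, how can a separator with $\log n$ portals record the number of vehicles at each portal? We construct separators whose portals form a few trees with short edges (Lemma~\ref{lem:portal}). Rounding errors can be carried along these trees, and $O(1)$ bits per portal remain. This solves instances with a constant number of kinds of walks (Lemma~\ref{lem:leaf}).

Second, how do we reduce to such instances? We cut the graph into regions of small diameter, each with a constant number of terminals. The regions become the leaves of a decomposition of width polynomial in $\log\log n$ (Theorem~\ref{thm:embed}).

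Third, how can the capacity be respected exactly? In a region with many tours, a small overload is cheap to repair. In a region with few tours, one extra client can force a whole extra tour, so loads must be exact. Even at our small width, there are too many exact loads to guess. We show that they can be taken from lists of size $n^{o(1)}$ computed in advance (Lemma~\ref{lem:structure}).

\subsection{Outline}
Section~\ref{sec:prelims} fixes notation and normalizes the instance. Section~\ref{sec:sep} constructs separators, and Section~\ref{sec:embed} constructs the embedding. Section~\ref{sec:ptas} proves Theorem~\ref{thm:main}, and Section~\ref{sec:conclusion} states what remains open.

\section{Preliminaries}\label{sec:prelims}

\subsection{Basics}

We write $d$ for distance in $G=(V,E)$. The set of edges with exactly one end in $X$ is $\partial X$, or $\partial_FX$ within a subgraph $F$. We assume $h\ge5$, so that $K_h$-minor-free graphs are closed under subdivision. They have $O(|V|)$ edges. Given vertex weights, a set is \emph{balanced} if it has between a $1/(2h)$ and a $1-1/(2h)$ fraction of the total weight.

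Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $h$ and $\ep$. They do not depend on a further small constant $\eta$, which is chosen last and has $1/\eta$ integral. Constants in $O_\eta(\cdot)$ may also depend on $\eta$.

\begin{lemma}[\cite{AGGNT}]\label{lem:pad}
Given a $K_h$-minor-free graph with unit edge-lengths and $\Delta>0$, one can sample in polynomial time a partition into parts that induce subgraphs of diameter at most $\Delta$, such that each edge is cut with probability $O(1/\Delta)$.
\end{lemma}

The next lemma is the multiplicative-weights form of the minimax principle.

\begin{lemma}[\cite{AHK}]\label{lem:minimax}
Let $|E|\le n^{O(1)}$ and $\beta\ge n^{-O(1)}$. Suppose that for every positive $x\in\mathbb R^E$ one can compute, in expected polynomial time, an object with penalties $p_e\in[0,n^{O(1)}]$ such that $\sum x_ep_e\le\beta\sum x_e$. Then one can sample, in expected polynomial time, such an object with $\mathbb E[p_e]\le2\beta$ for every $e$.
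\end{lemma}

When an object is good in expectation, we resample until it is within a constant factor of the bound. Expected running times are turned into worst-case ones by a time limit.

\subsection{Problem Statement}

Let $\OPT$ be the optimal cost and let $n=|V|+|S|$. The \emph{load} of a walk is the number of clients it serves. An instance is \emph{normalized} if all edges have length one, $1/\eta\le Q\le|S|$, and there is a number $D\ge n^{\Omega(1)}$ such that the diameter is at most $D$ and every client is at distance $\Omega(D)$ from $r$.

\begin{lemma}\label{lem:norm}
To prove Theorem~\ref{thm:main}, it suffices to find, with constant probability, a solution of cost $(1+O(\eta))\OPT$ for a normalized instance.
\end{lemma}
\begin{proof}
We use random bands as in~\cite{BKS}. Clients at distance zero from $r$ are served for free. Put every other client $v$ in band $\lfloor\ep\ln d(v,r)+\xi\rfloor$, with $\xi$ uniform in $[0,1]$. Consecutive clients $u,v$ of an optimal tour, with $d(u,r)\le d(v,r)$, are in different bands with probability at most $\ep\,d(u,v)/d(u,r)$. Visiting $r$ between them adds at most $2d(u,r)$. So for some $\xi$, solving the bands separately loses at most $2\ep\,\OPT$. We try all of the at most $|S|+1$ resulting partitions.

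Consider a band with distances in $[e^{-1/\ep}R,R]$. Delete the vertices farther than $2R$ from $r$ and the edges longer than $2R$. Round the lengths up to positive multiples of $\ep e^{-1/\ep}R/n^2$. Some optimal solution traverses at most $n^2$ edges, so this loses a factor of at most $1+\ep$. Subdivide the edges and rescale. Finally, cap $Q$ at the number of clients, replace every client by $1/\eta$ copies, and multiply $Q$ by $1/\eta$. A solution for the copies assigns the original clients fractionally to its tours, and a maximum flow makes that assignment integral. We repeat the algorithm for each band to make its failure probability small, and choose $\eta$ small enough.
\end{proof}

From now on the instance is normalized, and $n$ exceeds any constant we need. Put $m=\OPT/D=\Omega(1)$. An optimal solution has $O(m)$ tours, so $|S|=O(mQ)$. A closed walk through $r$ with load $q$ can be cut into feasible tours at an extra cost of at most $2Dq/Q$, as in~\cite{HR}.

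Put $\lambda=\log\log n$. We write $\pl$ for $\lambda^{O_\eta(1)}$ and $\plog$ for $(\log n)^{O_\eta(1)}$. Note that $2^{\pl}=n^{o(1)}$.

\section{Separators}\label{sec:sep}

All graphs in this section are connected and $K_h$-minor-free. The first lemma abstracts the argument of Alon, Seymour, and Thomas~\cite{AST}.

\begin{lemma}\label{lem:ast}
Let $G$ have vertex weights $w$ of total one, and let certain edge sets be called \emph{cheap}. Suppose that for every connected induced subgraph $F$ with $w(F)>1/2$ and every nonempty $A\subseteq V(F)$, we can find $U$ with $A\subseteq U\subseteq V(F)$ such that
\begin{enumerate}
\item[(a)] $\partial_FU$ is cheap, and
\item[(b)] for each $v\in U$ we can find sets $X_1,X_2,\ldots\subseteq V(F)$, each of weight at most $1/2$, such that $\bigcup_j\partial_FX_j$ is cheap and $\bigcup_jX_j$ is connected, meets $A$, and contains $v$.
\end{enumerate}
Then we can find a balanced set whose boundary is covered by $O(1)$ cheap sets.
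\end{lemma}
\begin{proof}
Every set whose weight we examine has its boundary covered by $h^2$ cheap sets, and we stop if it is balanced. So assume that each has weight below $1/(2h)$ or is \emph{large}, meaning that its weight exceeds $1-1/(2h)$.

We maintain disjoint connected sets $F,C_1,\ldots,C_s$, starting from $F=G$ and $s=0$. The set $F$ is large. The $C_i$ are pairwise adjacent, so $s<h$. Every edge leaving $F$ ends in some $C_i$, and the edges between $F$ and each $C_i$ are covered by $h$ cheap sets. Any $C_i$ that is not adjacent to $F$ is dropped.

Let $A_i$ be the set of neighbors of $C_i$ in $F$. Find the corresponding $U_i$ and keep only its components that meet $A_i$. If some $U_i$ is not large, put $X=U_i$ and add $X$ to $C_i$. Otherwise the $U_i$ have a common vertex $v$. Then let $X$ be the union of the sets given by (b) for $v$ and all $i$, and put $C_{s+1}=X$. (If $s=0$, apply (b) to any $A=\{v\}$.)

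In both cases $X$ is a union of sets of weight at most $1/2$ whose boundaries in $F$ are together covered by $h$ cheap sets. Accumulate these sets, and then the components of $F-X$, one at a time. No partial union is balanced, so some step adds weight more than $1/2$. That step adds a component of $F-X$, which is therefore large. It becomes the new $F$. The invariants hold, using $A_i\subseteq X$ in the first case. Since $F$ shrinks, the process stops.
\end{proof}

A first consequence is a known weighted separator theorem; see~\cite{MPW}.

\begin{lemma}\label{lem:l2}
Given vertex costs $c\ge0$, and vertex weights none of which exceeds half the total, one can find a balanced set whose boundary edges all touch a vertex set of cost $O(\|c\|_2)$.
\end{lemma}
\begin{proof}
Call an edge set cheap if its edges all touch a vertex set of cost at most $2\|c\|_2$. Let $\phi(v)$ be the least cost of a path in $F$ from $A$ to $v$, not counting $v$. Let $U=\{\phi\le\tau\}$, with $\tau$ uniform in $[0,\|c\|_2]$. A vertex $v$ is the inner end of an edge of $\partial_FU$ with probability at most $c(v)/\|c\|_2$, so (a) holds for some $\tau$. The vertices of a cheapest path give (b).
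\end{proof}

The second consequence is the main result of this section. A \emph{portal} is a pair $(z,t)$ of a vertex and a positive \emph{scale}.

\begin{lemma}\label{lem:portal}
Let $G$ have unit edge-lengths, at most $n$ vertices, and vertex weights none of which exceeds half the total. Given an integer $1\le K\le n$, one can sample a balanced set $U$, a rooted forest of portals with scales between $K^{-2}$ and $O(n)$, and a portal $(z_e,t_e)$ of the forest for each $e\in\partial U$, with the following properties.
\begin{enumerate}
\item[(i)] The forest has $O(1)$ trees and $O(K+\log n)$ portals, located at $O(K)$ distinct vertices.
\item[(ii)] A portal $(z,t)$ and its parent $(z',t')$ satisfy $t'=\Theta(t)$, and the sum of $d(z,z')/t$ over all such pairs is $O(K+\log n)$.
\item[(iii)] Every edge $e$ satisfies $\mathbb E\big[\mathbf 1_{e\in\partial U}\,(t_e+d(z_e,e))\big]=O(1/K)$.
\end{enumerate}
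\end{lemma}
\begin{proof}
By Lemma~\ref{lem:minimax}, it suffices to achieve (iii) on average with respect to given edge weights $x$ of total one. Replace every edge by a path of $K^2$ unit edges with the same value of $x$. The total is now $K^2$, and the edges at any vertex have total at most $2$.

In the subdivided graph, two portals are \emph{close} if their scales $t,t'$ satisfy $t'=\Theta(t)$ and their vertices are within distance $O(t)$. Call an edge set cheap if there is a tree of $O(K+\log n)$ portals on $O(K)$ vertices, with adjacent portals close, and an assignment of the edges to its portals with $d(z_e,e)=O(t_e)$ and $\sum x_et_e=O(K)$.

Suppose Lemma~\ref{lem:ast} applies. Restrict its balanced set to $V$ and divide all scales by $K^2$. Each cut edge of $G$ takes the portal of a cut edge on its path. Move the portals to original vertices by rounding along each path at a uniformly random threshold. This does not increase distances in expectation, so (i), (ii), and the averaged (iii) follow. It remains to verify (a) and (b) for given $F$ and $A$. Distances and boundaries are now taken in $F$.

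\medskip\noindent\emph{Centers.}
Call a set \emph{light} if its vertex weight is at most $1/2$ and the edges touching it have $x$-weight at most $2$. Around each vertex take the smallest ball that is not light. Greedily select disjoint ones in order of increasing radius, and let $Z$ be the set of their centers. Then $|Z|\le K^2+1$. Put $\rho(v)=\max\{1,d(v,Z)\}$, and let $\rho(e)$ be the smaller value at the ends of $e$.

By the greedy choice, balls around $v$ of radius less than $\rho(v)/2$ are light. Concentric balls have disjoint boundaries. Hence some ball $B_v$ around $v$, with radius in $[\lfloor\rho(v)/4\rfloor,\rho(v)/2)$, has $x(\partial B_v)\le8/\rho(v)$.

\medskip\noindent\emph{Clusters.}
We build nested families of disjoint connected \emph{clusters}. Level $0$ consists of the singletons of $Z$. For a large constant $R$, level $i$ is obtained from level $i-1$ in two steps, the first of which follows Englert et al.~\cite{Englert}.
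\begin{itemize}
\item \emph{Grow.} Partition $F$ by Lemma~\ref{lem:pad} with $\Delta=R^i$. In each part, take the components formed by the vertices not yet covered by clusters. If such a component has a covered neighbor in the same part, attach it to the cluster of the first such neighbor in a fixed order.
\item \emph{Merge.} Apply Lemma~\ref{lem:pad} to the adjacency graph of the clusters, with a constant $\Delta$ for which the cut probability is at most $1/2$. Merge the clusters in each part.
\end{itemize}
At the first level with $R^i\ge|V(F)|$ we take $F$ as the only cluster and stop. By induction, any two vertices of a level-$i$ cluster are within distance $cR^i$, for a constant $c\ge1$. Clusters of different levels are regarded as distinct. Two clusters are \emph{in contact} if they have the same level and an edge joins them.

For an edge $e$, let $k(e)$ be the least level $k$ with $cR^k\ge\rho(e)$. Neither end is covered before this level. Let $i(e)$ be the first level at which both ends are covered, and $j(e)$ the first at which they are in the same cluster. Put $a(e)=j(e)-k(e)$ if $e$ lies on the boundary of some cluster, and $a(e)=0$ otherwise. Thus $e$ lies on at most $2a(e)$ boundaries. We claim that
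\begin{equation}\label{eq:moments}
\mathbb E\big[R^{i(e)}\big]=O(\rho(e))\qquad\text{and}\qquad\mathbb E\big[R^{i(e)}a(e)\big]=O(1).
\end{equation}

Write $k=k(e)$, and fix shortest paths from the ends of $e$ to $Z$. If the partition of level $i$ cuts neither path, both ends are covered at level $i$. This fails with probability $O(R^{k-i})$, independently for each level. So $\Pr[i(e)=i]=O(R^{2(k-i)})$, which gives the first bound.

For the second, let $l\ge k$ be the first level at which an end is covered. If $a(e)>0$, then either $l=0$ or the partition of level $l$ cuts $e$. For a given $l$ this has probability $O(R^{-l})$. At least two of the levels $i-1,i-2,i-3$ differ from $l$. Also, given all grow steps, $j(e)-i(e)$ has expectation $O(1)$. So the second expectation is at most
\[\sum_{k\le l\le i}O\big(R^i\,(i-k+1)\,R^{-l}\,R^{2(k-i)}\big)=O(1).\]

For a cluster $C$, let $\mathcal D(C)$ be the set of descendants of $C$, including $C$, that are in contact with a cluster outside $C$. Define
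\[\omega(C)=|\mathcal D(C)|+\sum_{e\in\partial C}x_eR^{i(e)}.\]
Let each $z\in Z$ own itself, and let each attached component inherit the owner of the neighbor it was attached through. The vertices with a given owner form a connected set, so only $O(|Z|)$ pairs of owners are ever adjacent. Once a pair is adjacent, each merge step unites it with probability at least $1/2$. A pair that is adjacent but not united for $\xi$ levels contributes at most $2\xi^2$ to $\sum_C|\mathcal D(C)|$. So this sum has expectation $O(K^2)$. Put $\ell(e)=1/\rho(e)+a(e)$. By~\eqref{eq:moments}, we can fix the clusters so that
\begin{equation}\label{eq:total}
\sum_C\omega(C)+\sum_ex_eR^{i(e)}\ell(e)=O(K^2).
\end{equation}

The clusters of weight more than $1/2$ form a chain of length $O(\log n)$. Reset $\omega$ to $\infty$ for these. Give each cluster $C$ of level $i$ a portal $(z_C,R^i)$ with $z_C\in C$, using one common vertex for the whole chain.

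\medskip\noindent\emph{The set $U$.}
Give each edge $e$ the length $\ell(e)$. Add a \emph{jump} of length $\omega(C)$ between any two vertices of a cluster $C$. Add a jump of length $\omega(C)+\omega(C')$ between any vertices of two clusters $C,C'$ in contact. Let $\phi$ be the resulting distance from $A$, and let $U=\{\phi\le\tau\}$, with $\tau$ uniform in $[0,K]$.

\medskip\noindent\emph{Property (a).}
For each $e\in\partial U$ and each level $i\ge i(e)$, consider the one or two level-$i$ clusters containing the ends of $e$, and select the portal of the one with larger $\omega$. Portals selected by $e$ at consecutive levels are close, and the top level has one cluster. So the selected portals can be joined into a tree. Assign $e$ to its portal of level $i(e)$.

An edge $e$ is cut with probability at most $\ell(e)/K$. A cluster $C$ outside the chain is selected only if $|\tau-\phi(z_C)|\le2\omega(C)$. By~\eqref{eq:total}, $\partial U$ is cheap for some $\tau$.

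\medskip\noindent\emph{Property (b).}
Take a path of length at most $K$ from $A$ to $v$. The maximal clusters used by its jumps are disjoint, and their $\omega$-values sum to at most $K$. Contract them and remove cycles from the path. We get a sequence of distinct clusters and outside vertices, consecutive ones being linked by an edge of the path or by a contact jump.

Cover each run of outside vertices by balls: take $B_u$ for its first vertex $u$, advance $\lfloor\rho(u)/4\rfloor+1$ steps, and repeat. Each completed advance uses $\Omega(1)$ of the path's length. So does each link that involves a cluster. Hence there are $O(K)$ balls and clusters. These are the sets $X_j$.

Assign $\partial B_u$ to the portal $(u,\rho(u))$, which contributes at most $8$ to $\sum x_et_e$. For a cluster $C$ of level $i$, take the portals of $C$ and of $\mathcal D(C)$. They form a subtree of the hierarchy. Assign $e\in\partial C$ to $C$ if $i(e)\ge i$. Otherwise assign it to the level-$i(e)$ cluster containing its inner end, which is in $\mathcal D(C)$. This contributes at most $\omega(C)$.

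It remains to connect these portals. Consecutive balls of a run have close portals. A contact jump between $C$ and $C'$ gives close portals in $\mathcal D(C)$ and $\mathcal D(C')$. If a linking edge $e$ lies in $\partial C$, the level of $C$ is between $k(e)$ and $j(e)$. So $O(a(e))$ new portals at an end of $e$ lead from the portal of $C$ down to scale $\Theta(\rho(e))$, which is the scale of an adjoining ball. We have used $O(K)$ portals in all.
\end{proof}

\section{Embedding}\label{sec:embed}

A \emph{layout} is a rooted binary tree in which each node $P$ has a set $B(P)\subseteq V$ of \emph{terminals}, and each client is assigned to a leaf. The depot is a terminal of every internal node, and the terminals of a leaf are terminals of its parent.

The \emph{host graph} has a vertex $(P,v)$, called a \emph{position}, for each terminal $v$ of $P$ and, if $P$ is a leaf, for each client $v$ of $P$. Any two positions $(P,u),(P,v)$ are joined by a \emph{hop} of length $d(u,v)$. If $v$ is a terminal of adjacent nodes $P,P'$, then $(P,v)$ and $(P',v)$ are joined by a \emph{crossing} of length zero. Tours in the host graph start and end at $(\text{root},r)$.

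\begin{theorem}\label{thm:embed}
One can sample in polynomial time a layout of depth $O(\log n)$ in which every node has $\pl$ terminals, every leaf has at most $k_0=O(1/\eta^2)$ terminals, and the terminals and clients of each leaf are within distance $\eta D$ of each other. With probability at least $1/2$ the layout is \emph{good}, which means the following. It has $m\pl$ leaves. The host graph has a solution with $O(m)$ tours and cost $(1+O(\eta))\OPT$, in which each tour uses each crossing at most twice, and leaves are entered $m\plog$ times in total.
\end{theorem}

We first embed $G$ down to the resolution $\delta_0=D/(\log n)^{2/\eta}$. As in~\cite{CLPP}, we cut along a hierarchy of clusters. A potential function avoids paying for every level of the recursion.

\begin{lemma}\label{lem:coarse}
One can sample a partition of $V$ into sets of diameter at most $\delta_0$, a center for each set, and a graph $H$ with a tree decomposition of width $\pl$, as follows. The vertices of $H$ are the centers and further copies of vertices of $G$. An edge $ab$ of $H$ has length $d(a,b)+\delta_0$. Write $\bar v$ for the center of the set containing $v$, and call an edge $uv$ of $G$ \emph{kept} if $\bar u=\bar v$ or $\bar u\bar v\in E(H)$. Then every edge $uv$ of $G$ satisfies
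\[\mathbb E[d_H(\bar u,\bar v)]=O(1)\qquad\text{and}\qquad\mathbb E[\mathbf 1_{uv\text{ not kept}}\;d_H(\bar u,\bar v)]=O(\eta).\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:minimax} to $\eta$ times the first quantity plus the second. It then suffices to achieve both bounds on average for given edge weights $x$ of total one.

Applying Lemma~\ref{lem:pad} from the top down, build nested partitions into connected clusters of diameter at most $2^i\delta_0$, for $0\le i\le L=O_\eta(\lambda)$, with $V$ as the top cluster. Let $\Gamma$ be the multigraph obtained by contracting the level-$0$ clusters to their centers. For an edge $e$ of $\Gamma$, put $p(e)=x_e2^i\delta_0$, where $i$ is the level of the lowest cluster containing both ends. In expectation $\delta_0\,x(E(\Gamma))=O(1)$ and $p(E(\Gamma))=O(L)$. Fix a hierarchy with these bounds.

Each level-$0$ cluster is represented by its vertex of $\Gamma$, and each higher cluster by a new copy of one of its vertices. We obtain $H$ from $\Gamma$ by \emph{rerouting} some edges, that is, replacing each by two edges through the representative of its lowest common cluster. It suffices to reroute edges of total $p$-weight $O(\eta)$.

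\medskip\noindent\emph{Splitting a piece.}
A piece has a vertex set $X\subseteq V(\Gamma)$, a set of \emph{live} edges inside $X$, and a set $\mathcal S$ of clusters meeting $X$. We start with all of $\Gamma$ and with $\mathcal S=\emptyset$. Let $\mu$ be the $p$-weight of the live edges, and let $c(C)$ be that of the live edges in $\partial C$. We use three weight functions on $X$: unit weights; the $p$-weight of the incident live edges; and one unit for each $C\in\mathcal S$, placed on a vertex of $C\cap X$.

Put $N=\log^4n$, and call $C$ \emph{active} if $c(C)>\mu/N$. For $i=0,\ldots,L$, we \emph{open} clusters of level $i$ as follows, with a parameter $K$ chosen below. First open the parents of opened clusters, and all clusters with more than $1/8$ of one of the three weights. Let $A_i$ be the current sum of $c(C)$ over the unopened active clusters of level $i$. While one of these has $c(C)>A_i/K^2$, open it. Each such step multiplies $A_i$ by at most $1-1/K^2$. So at most $\kappa=O(L^2K^2\log N)$ clusters are opened.

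Call the opened level-$0$ clusters \emph{pinned}, and call the maximal unopened clusters \emph{cells}. Contract the cells, give them the costs $c$, and give the pinned vertices cost and weight zero. By $O(1)$ applications of Lemma~\ref{lem:l2}, divide the cells into $O(1)$ parts, each with at most $1/4$ of each of the three original weights. Reroute the live edges between different parts. The unopened clusters of level $i$ satisfy $\sum c(C)^2\le A_i^2/K^2+2\mu^2/N$, so the rerouted weight is
\begin{equation}\label{eq:reroute}
O\Big(\sum_iA_i/K+L\mu/\sqrt N\Big).
\end{equation}

The rerouted edges, and the edges between pinned vertices, cease to be live. Each part yields a child piece. The child has the vertices of $X$ in that part, the pinned vertices, the remaining live edges with an end in that part, and those clusters that are opened or in $\mathcal S$ and meet its vertex set. We stop when $|X|\le4\kappa$, so the depth is $O(\log n)$.

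\medskip\noindent\emph{Width.}
An unopened cluster meets at most one child. So a child has at most $|\mathcal S|/4+\kappa$ clusters, and $|\mathcal S|\le2\kappa$ always. Let the bag of a piece consist of the representatives of $\mathcal S$ and of the opened clusters, together with $X$ if the piece is final. A cluster stays inside one piece until it is first opened. After that it is in the bag of every descendant that it meets. The lowest common cluster of a rerouted edge is opened when the edge is rerouted. Hence the bags form a tree decomposition of $H$ of width $O(\kappa)$.

\medskip\noindent\emph{Rerouted weight.}
Give a piece the potential $\Psi=\sum_C\psi(c(C),\mu)$, where $\psi(c,\mu)=c\ln(1+Nc/\mu)$. Then $0\le\Psi\le O(L\mu\log N)$. The function $\psi$ is convex and homogeneous, hence subadditive, and it decreases in $\mu$.

Suppose edges of weight $\mu'$ cease to be live in a split. Removing them, with $\mu$ held fixed, lowers $\Psi$ by $O(L\mu'\log N)$. Distributing the other edges among the children does not lower the total contribution of any cluster. The remaining boundary edges of an unopened active cluster $C$ all go to one child, whose live weight is at most $\mu/2$. So either half of $c(C)$ was removed, or the contribution of $C$ now rises by $\Omega(c(C))$. Thus, for a suitable constant $c_1$,
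\[\sum_iA_i=O\Big(\sum_{\text{children}}\Psi-\Psi+c_1L\mu'\log N\Big).\]
Summing~\eqref{eq:reroute} over all pieces gives $O(L\log N/K+L\log n/\sqrt N)\cdot p(E(\Gamma))$. This is $O(\eta)$ for a suitable $K=\pl$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Sample $H$ by Lemma~\ref{lem:coarse}, and let $k=\pl$ be a large constant times the bound on its width. Put $\delta_2=\eta D/12$ and $\delta_1=\eta\delta_2/k$. We modify an optimal solution as we build the layout.

\medskip\noindent\emph{The top of the tree.}
Let $Z$ be a maximal set of centers of clients with pairwise distances in $H$ at least $\delta_1$. The optimal tours give a closed walk in $H$ through $Z$ of expected length $O(\OPT)$. So $\mathbb E|Z|\le m\pl$.

Recursively split the edges of $H$ in two, using bags as balanced separators. A node $P$ has a subgraph $H_P$. Its terminals are its separator and the terminals of its parent that lie in $H_P$. Alternately balance the inherited terminals and the non-terminal vertices of $Z$. Stop when at most one of the latter remains, and make it a terminal. This gives depth $O(\log n)$, $O(|Z|)$ nodes, and fewer than $k$ terminals per node. Every vertex that $H_P$ shares with the rest of $H$ is a terminal of $P$. So a path of $H$ between two terminals can be followed by hops and crossings at no greater length.

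\medskip\noindent\emph{Regions.}
Each internal node $P$ draws an independent radius $\rho_P\in[\delta_0,\delta_1]$, with density $f(s)$ proportional to $s^{-1-\eta}$. Since $(\delta_1/\delta_0)^\eta\ge1+\log n$, we have
\[f(s)\le\frac\eta s\Big(\Pr[\rho_P\ge s]+\frac1{\log n}\Big).\]
From the top down, $P$ \emph{captures} the uncaptured vertices of $H_P$ within $H$-distance $\rho_P$ of $B(P)$. A bottom node captures all its remaining vertices. Give each node $P$ a new child, its \emph{region}, which has terminals $B(P)$ and holds the vertices captured by $P$. Each vertex $v$ of $G$, with its clients, goes to the region of $\bar v$. Then add $r$ to all terminal sets.

Every client is within $2\delta_1$ of a terminal of its region. At a bottom node, this holds because a shortest path in $H$ from the client's center to $Z$ meets a terminal.

Consider an edge $ab$ of $H$ of length $\ell$. Both ends are captured on the root-to-bottom path of nodes whose subgraphs contain the edge. Put $s_P=\max\{\delta_0,d_H(\{a,b\},B(P))\}$. Let $\pi_P$ be the probability that neither end is captured above $P$. The probability that $P$ is the first to capture an end, and captures only one, is at most $\pi_P\ell f(s_P)$.

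Suppose this happens, with $a$ captured by $P$ and $b$ by a descendant $P'$. Hop from $a$ to the terminal of $P$ nearest in $H$, and follow the path in $H$ from there back through $a$ to $b$. This path meets $B(P')$. There we enter the region of $P'$ and hop to $b$. The detour is at most $2s_P$. Since $\sum_P\pi_P\Pr[\rho_P\ge s_P]\le1$, the expected detour is $O(\eta\ell)$. The ends lie in different regions with probability $O(\ell/\delta_0)$.

Now consider an edge $uv$ of an optimal tour. If it is kept and its ends are in one region, leave it. If it is kept and they are not, use the detour for $\bar u\bar v$, which costs $O(s_P)$. If it is not kept, follow a shortest path of $H$ from $\bar u$ to $\bar v$, with detours. By Lemma~\ref{lem:coarse}, the expected extra cost is $O(\eta)\OPT$. The expected number of visits to regions is $O(m+\OPT/\delta_0)=m\plog$. Inside each region, shortcut the tours to hops between terminals and clients.

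\medskip\noindent\emph{Small diameter.}
In each region, draw $\rho$ uniformly from $[\delta_2,2\delta_2]$. Assign each client and terminal to the first terminal $o$, in a fixed order, within distance $\rho$. Create a node for each $o$, whose terminals are those of the region within $3\delta_2$ of $o$. Hang these nodes below the region, and keep the tree binary by adding copies of nodes.

The ends of a hop of length $\ell$ are separated with probability at most $k\ell/\delta_2$. In that case, route the hop through the terminals nearest to its ends, which adds at most $8\delta_1$. The expected increase is $O(\eta\ell)$.

\medskip\noindent\emph{Few terminals.}
For the node of $o$, work in the subgraph induced by the ball of radius $6\delta_2$ around $o$. It has diameter at most $\eta D$ and preserves the distances between the node's clients and terminals. While a node has $t>k_0$ terminals, apply Lemma~\ref{lem:portal} with $K=\lceil\sqrt t\,\rceil$ and unit weights on these terminals. Each side becomes a child, with its own clients and terminals and with the $O(K)$ portal vertices as new terminals. The parent receives the portal vertices and $r$.

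A hop between the sides is routed through the portal of a cut edge on a shortest path. Its length grows by a factor $1+O(1/\sqrt t)$ in expectation. For $k_0$ a large constant times $1/\eta^2$, the number $t$ decreases geometrically. So the overall factor is $1+O(\eta)$, and each region yields $\pl$ leaves.

Finally, while a tour uses a crossing three or more times, delete two uses. The tour remains connected and Eulerian. It then enters leaves only $\pl$ times per region that it visits. Markov's inequality, applied to the excess cost and the two counts, completes the proof.
\end{proof}

\section{PTAS for Capacitated Vehicle Routing}\label{sec:ptas}

\subsection{Solving a leaf}

A \emph{request} consists of a set of clients and $O_\eta(1)$ \emph{bundles} $(a,b,N,Y)$, with $1\le N\le n^{O(1)}$. A solution provides $N$ walks from $a$ to $b$ for each bundle, with total load at most $Y$, so that all the clients are served.

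\begin{lemma}\label{lem:leaf}
Given a feasible request, one can find in polynomial time a solution that, with probability at least $1/2$, has length at most $1+\eta$ times the minimum.
\end{lemma}
\begin{proof}
Create two \emph{ports} for each bundle, located at $a$ and $b$. Call clients and ports \emph{items}. Give each bundle a color. Its walks correspond to a connected multiset of directed hops between items, with net outflow $N$ at its first port, $-N$ at its second, and zero elsewhere.

\medskip\noindent\emph{Decomposition.}
Let $K=\Theta_\eta(\log n)$ be large enough. We recursively split the items into \emph{pieces}, given weights on the items. If one item has more than half the weight, we skip the split. Otherwise, if one vertex holds more than half, we separate off items at that vertex with between $1/4$ and $3/4$ of the weight, and give both sides a new port there. Call this a \emph{trivial} split. Otherwise we apply Lemma~\ref{lem:portal} to $G$, divide the items according to $U$, and give both sides a new port for each portal.

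At odd depths each client has weight one. We stop at pieces with at most one client, so the depth is $O(\log n)$. At even depths only ports have weight. Original ports, ports of trivial splits, and roots of portal forests have weight $K$. Any other port created $j$ levels earlier has weight $\min\{K,\beta^j\}$, where $\beta>1$ is a constant with $\beta^2(1-1/(2h))<1$. Each split adds weight $O(K)$. So by induction the ports of any piece have total weight $O(K)$.

\medskip\noindent\emph{Rounding.}
We modify an optimal solution from the top down. At a trivial split, hops between the sides go through the new port at no cost. At any other split, each such hop goes through the portal of a cut edge $e$ on a fixed shortest path. Let $T$ be the sum of $t_e$ over these hops. By Lemma~\ref{lem:portal}(iii), both $T$ and the total detour are in expectation an $O(1/K)$ fraction of the current length in the piece.

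If $T>0$, let $u$ be the power of two in $[T/K,2T/K)$. For each color, process the portal forest from the leaves up. At a non-root portal $(z,t)$, round the net flow from the first side to the second toward zero, to a multiple of $\lceil u/t\rceil$. Move the remainder to the parent $(z',t')$. Each unit is moved by adding a hop between $z$ and $z'$ on one side and the reverse hop on the other. This preserves connectivity and the flows at older ports.

The remainder is less than $u/t$. By Lemma~\ref{lem:portal}(ii), the cost is $O(uK)=O(T)$ per color. If $f_z$ was the flow at $(z,t)$ before rounding began, the multiplier at this portal has absolute value at most $|f_z|t/u$ plus a constant times its number of children. So the multipliers have $\ell_1$-norm $O(K)$.

With probability at least $1/2$, all these changes increase the length by a factor of at most $1+\eta$. In that event all flows are $n^{O(1)}$. Indeed, hops across a nontrivial split have positive length, rounding does not increase the total absolute flow, and a trivial split at most doubles the total absolute flow at the ports of a piece.

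\medskip\noindent\emph{Counting flow vectors.}
A piece has $O(1)$ ports of weight $K$, and we record their flows exactly. The other ports come from the last $O(\log K)$ splits, each with $O(\log n)$ choices of $u$. The split $j$ levels up contributes $s_j=O(K\beta^{-j})$ ports. There are $2^{O(\sqrt{Ks_j})}$ integer vectors of length $s_j$ and $\ell_1$-norm $O(K)$, and $\sum_j\sqrt{Ks_j}=O(K)$. So there are only $n^{O_\eta(1)}$ flow vectors.

\medskip\noindent\emph{Dynamic program.}
A state of a piece records a flow vector, the load of each color, and the set of (color, port) pairs in use. A partial solution must connect each of its hops and clients to a pair in use, and it partitions these pairs by connectivity. At the root we identify the first ports of all colors and require a single component.

We use the theorem of Bodlaender, Cygan, Kratsch, and Nederlof~\cite{BCKN}. Any family of weighted partitions of an $s$-set can be reduced to at most $2^s$ members, in time $2^{O(s)}$ times its size, while preserving, for each partition $q$, the least weight of a member whose join with $q$ has one block. We apply this to each state. Children are combined by matching their flows and used pairs at the new ports and adding their loads.

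In a final piece, a partial solution consists of a spanning forest of its hops together with a flow. We add forest hops one at a time, recording the imbalance vector and the used pairs, and reducing the partitions as above. The imbalance has $\ell_1$-norm $O_\eta(K)$, so it takes $2^{O_\eta(K)}$ values. A minimum-cost flow then completes it to the required flow vector.

The program takes polynomial time. Its output is valid, and in the event above it is no longer than the rounded solution.
\end{proof}

There are only polynomially many requests for the client sets of the leaves. By repetition, we may assume that all of them are solved within a factor $1+\eta$.

\subsection{Plans}

The main dynamic program assembles tours from interchangeable parts. Fix a large enough $J=\pl$. A \emph{token} has two unordered \emph{ends} $a,b\in V$, an integer \emph{threshold} $\theta\in[0,Q]$, and a \emph{level} in $\{0,\ldots,J\}$. It is either \emph{hard} or \emph{soft}. It stands for a walk between $a$ and $b$ of load about $\theta$ or less. The following \emph{operations} can be performed at a node $P$ of the layout.

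\begin{itemize}
\item \emph{Hop.} Produce any token, at cost $d(a,b)$.
\item \emph{Join.} Consume tokens with ends $a,b$ and $b,c$ and thresholds $\theta_1,\theta_2$. Produce a token with ends $a,c$, threshold $\theta$, and a higher level than both. A hard output requires $\theta_1+\theta_2\le\theta$. A soft output requires soft inputs and $\theta_1+\theta_2\le(1+\eta/J)\theta$.
\item \emph{Close.} Consume a token, at cost $d(r,a)+d(b,r)$.
\item \emph{Discard.} Consume a soft token with $a\in B(P)$, at cost $d(a,b)+4D\theta/Q$, and \emph{mark} the position $(P,a)$.
\item \emph{Serve.} This is done exactly once at each leaf. Choose a request for the clients of the leaf, with ends among its terminals, and pay for the solution from Lemma~\ref{lem:leaf}. In a \emph{hard service}, each bundle has $N=1$ and produces a hard token with ends $a,b$ and threshold $Y$. A \emph{soft service} marks a terminal position of the leaf, and its bundles produce soft tokens with ends $a,b$, called \emph{slots}. A \emph{plain} bundle produces $N$ slots with a common threshold. An \emph{elastic} bundle has $a=b$ and $N=1$, and produces any multiset of slots. In both cases $Y$ must be at most $1+4\eta$ times the sum of the thresholds. Tokens produced by a service have level $0$.
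\end{itemize}

A \emph{plan} is a multiset of operations in which every token is produced as often as it is consumed, together with a tree in the host graph that connects all marked positions to $(\text{root},r)$. Its cost is that of the operations plus twice the length of the tree.

A plan constrains only the total load of each bundle. Rebalancing walks that share their endpoints is an idea from Sitters~\cite{Sitters}, and dropping a short stretch of an overloaded tour comes from Das and Mathieu~\cite{DM}.

\begin{lemma}\label{lem:realize}
A plan of cost $W$ can be converted in polynomial time into a feasible solution of cost $(1+O(\eta))W+O(\eta)\OPT$.
\end{lemma}
\begin{proof}
Match productions with consumptions arbitrarily. Levels increase, so each closed token expands into a tour made of hops, walks of hard services, and slots. The discarded tokens, each closed up by a hop, and the doubled tree form one more closed walk through $r$, the \emph{sweeper}. If a closed or discarded token contains hard-service load $y$ and slots of total threshold $y'$, then $y+e^{-\eta}y'\le\theta$.

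We now fill the slots. In a leaf without clients, we use the walks in any order. A tour with a slot in any other leaf has length $\Omega(D)$. So only $O(W/D)+1$ closed walks, counting the sweeper, have such slots.

For a bundle with $s$ slots, list the loads of its $s$ walks, padding an elastic bundle with $s-1$ empty walks. Take the convex hull of all permutations of this vector. It contains the point that divides the load in proportion to the thresholds: this is the barycenter for a plain bundle, and the hull is a full simplex for an elastic one. At this point each slot receives at most $1+4\eta$ times its threshold.

In the product of these polytopes, fix the total received by each closed walk, and move to an extreme point by linear programming. It lies on a face of the product of dimension $O(W/D)+1$. Every face of a permutohedron is a product of permutohedra. So the slots and walks of each bundle split into blocks, each with equally many slots and walks and with equal totals. A block whose walks have equal loads may be split into singletons. The dimension of the face is then the sum over the blocks of their size minus one.

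In a block of size one, the slot takes the walk. In a block of size $j\ge2$, concatenate the walks using hops, and cut the result into $j$ stretches with the prescribed fractional loads. Leave out the clients at the cuts, and connect each stretch to the ends of its slot. The leaf has diameter at most $\eta D$, so this costs $O(j\eta D)$. In total we pay $O(\eta(W+D))$ and leave out $O(W/D+1)$ clients.

Each tour now exceeds $Q$ by at most an $O(\eta)$ fraction of the clients in its slots. By averaging, we can remove the excess as a cyclically consecutive set of these clients that spans an $O(\eta)$ fraction of the tour's length. Add the removed stretches and the left-out clients to the sweeper. It passes a terminal of every softly served leaf, so each connection costs $O(\eta D)$.

The load of the sweeper is at most twice the total discarded threshold, plus $O(\eta|S|+W/D+1)$. Cutting it into feasible tours costs $2D/Q$ per unit of load. The first term is paid for by the discards. The rest costs $O(\eta)(W+\OPT)$, since $|S|=O(mQ)$ and $Q\ge1/\eta$.
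\end{proof}

\subsection{A sparse plan}

The \emph{surplus} of a token at a node $P$ is the number of times it is produced in the subtree of $P$, minus the number of times it is consumed there. Call a nonnegative integer \emph{round} if it has at most $\lceil\lambda^2\rceil$ significant binary digits. There are $2^{\pl}$ round numbers up to $n^{O(1)}$. Rounding to one of them has relative error at most $2^{1-\lambda^2}$, which is below every $1/\plog$.

\begin{lemma}\label{lem:structure}
One can compute a set $\mathcal K(P)$ of $2^{\pl}$ tokens for each node $P$ such that the following holds if the layout is good. There is a plan of cost $(1+O(\eta))\OPT$ that produces $m\plog$ tokens in all. For every node $P$, only $\pl$ distinct tokens are produced at $P$, are consumed at $P$, or have nonzero surplus at $P$, and all of them are in $\mathcal K(P)$.
\end{lemma}
\begin{proof}
We start from the solution of Theorem~\ref{thm:embed}.

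\medskip\noindent\emph{Step 1: hard and soft leaves.}
A \emph{segment} is a maximal part of a tour inside a leaf. A tour has at most $k_0$ segments in each leaf. Call a leaf \emph{short} if its clients have a spanning tree of length at most $2k_0D$ in the metric $d$. A leaf and its segments are \emph{hard} if the leaf is short and fewer than $k_0/\eta$ tours enter it. Otherwise they are \emph{soft}. A hard leaf has at most $M=k_0^2/\eta$ segments, so there are $m\pl$ hard segments.

Cut the tours at $O(\eta m)$ places between segments, returning to the depot, so that each tour has $\pl$ hard segments and $\plog$ segments in all. A tour then uses each crossing $O(1)$ times. Replace every visit to a subtree that contains no segment by a hop, and merge consecutive hops at internal nodes.

Call a position \emph{busy} if at least $1/\eta$ tours visit it. The tours, scaled by $\eta$, form a feasible solution of the cut relaxation of Steiner tree for the busy positions and $(\text{root},r)$. This relaxation has integrality gap at most two~\cite{GW}, so a tree of length $O(\eta)\OPT$ connects them. Every short soft leaf has a busy terminal. The segments of a leaf that is not short have total length at least $k_0D\ge D/\eta$. So there are $O(\eta m)$ such leaves, and we connect each to the depot directly. The resulting tree is the tree of our plan.

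\medskip\noindent\emph{Step 2: soft tokens.}
The \emph{value} of a subwalk without hard segments is its load, rounded down to a round number. We represent such a subwalk by a soft token with the same ends and with its value as threshold.

First consider the $N$ segments with ends $a,b$ in a soft leaf, in order of increasing load. If $N\le1/\eta^2$, each forms its own plain bundle. Otherwise put $s=\lceil\eta^2N\rceil$ and $u=\lceil\eta N\rceil$. Divide the first $N-u-s$ segments into consecutive plain bundles of size $s$, the last possibly smaller. Each bundle has the value of its heaviest segment as threshold. The slot of segment $i$ replaces segment $i+s$, and hops replace the first $s$ segments.

The last $u+s$ segments are concatenated, using hops, into an elastic bundle at $a$. Each of the last $u$ segments is replaced by a hop and an elastic slot with the segment's value as threshold. This is allowed because $s/u\le2\eta$. The extra cost is $O(\eta N)\,d(a,b)$. After at most one join with a hop, every soft segment has its token.

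To build longer subwalks we use shortcuts in the tree, in the spirit of~\cite{FL}. A node $P$ \emph{sees} itself, and it sees an ancestor $A$ if, for some $i$, the depth of $A$ is a multiple of $2^i$ and $P$ is at most $2^i$ levels below $A$. A node sees $O(\lambda)$ nodes. If $P$ sees $A$, so does every node between them. The \emph{home} of a token is the position at the deeper end of its subwalk. We maintain the following invariant.
\begin{quote}
($*$) Every token is produced and consumed at nodes that see the node of its home.
\end{quote}

A \emph{descent} from $A$ to $P$ is a subwalk that starts at $A$, ends at its descendant $P$, and stays in the subtree of $A$. It is an \emph{excursion} if $P=A$. It is \emph{dyadic} if the depths of $A$ and $P$ are $j2^i$ and $(j+1)2^i$ for some $i,j$. A descent can be split at any intermediate node, at the last time it enters that node's subtree. So every descent with $P\ne A$ splits into $O(\lambda)$ dyadic ones. The same applies to reversed descents.

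We claim that the token of any excursion or dyadic descent without hard segments can be built by joins of depth $\pl$ that respect ($*$). A dyadic descent is halved repeatedly, the two halves being joined at the deepest of the three nodes involved. After $O(\lambda)$ rounds it spans one level. It then consists of $\pl$ hops, crossings, and excursions at children of its upper node. We join these one at a time, each at the deeper node involved.

An excursion at a leaf is a segment, and an excursion without segments is a hop. Any other excursion consists of a descent to the leaf of its median segment, that segment, and a reversed descent. Split both descents at the same $O(\lambda)$ nodes into dyadic ones, and join from the inside out. Each dyadic descent has at most half the segments of the excursion. So this recursion has $O_\eta(\lambda)$ rounds, which proves the claim. The joins are valid because rounding loses less than a factor $1+\eta/J$. The level of a token is its height in this construction.

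A tour without hard segments is an excursion at the root, and we close its token.

\medskip\noindent\emph{Step 3: shares.}
Using a spanning tree, the algorithm divides the clients of each short leaf into $\pl$ \emph{cells}, each lying on a path of length at most $\delta_3$. Here $\delta_3=D/\pl$ is so small that $O_\eta(\delta_3)$ per leaf sums to $O(\eta)\OPT$. In a hard leaf, a \emph{group} $\gamma$ is the union of all cells served by a given set of segments. There are at most $2^M$ groups. The \emph{share} of a segment in $\gamma$ is the number of clients of $\gamma$ that it serves.

Call new integer shares \emph{admissible} if each is at least the old share rounded down, and the shares in each group $\gamma$ sum to at least $|\gamma|$. Given admissible shares, the segments can serve the leaf within these shares at extra cost $O_\eta(\delta_3)$. Indeed, a share falls by at most a $2^{1-\lambda^2}$ fraction, so the segment can release all the excess from the one cell where it serves the most clients. Every segment of the group passes that cell, and can collect released clients by a detour of length $2\delta_3$.

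Form a bipartite multigraph between tours and groups, with an edge for each positive share. We apply pipage rounding~\cite{AS}. While the edges whose shares are not round contain a cycle, add and subtract one alternately along it until some share becomes round. All totals are preserved, and no share passes a round number. The non-round edges end up forming a forest. Root each tree at a tour, treating an isolated tour as a root.

Next we make the trees shallow. Choose a residue modulo $1/\eta$, and cut the parent edge of every non-root tour whose number of ancestor tours has this residue. To cut an edge, round its share down. Then add a new tour that goes from the depot along a copy of the segment and back. Its share in that group is the difference between the rounded-up and rounded-down values, which is a power of two and at most $Q$. For the best residue the new tours cost $O(\eta)\OPT$. Hard leaves now have at most $2M$ segments.

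Call the current shares $y_e$. They are admissible and overload no tour. The \emph{generation} of a tour is its height in the remaining forest, which is $O(1/\eta)$.

\medskip\noindent\emph{Step 4: hard tokens.}
Between each two consecutive hard segments of a tour, choose as \emph{station} a position at the highest node visited. The start and end of the tour are also stations. The stations divide the tour into \emph{legs}, each consisting of a descent, a hard segment, and a reversed descent. Split the descents into dyadic ones and build their tokens by Step~2. The \emph{soft value} of a leg is the sum of the values of these $O(\lambda)$ tokens.

The \emph{closing leg} of a tour is the one that contains its parent edge; for a root it is any leg. Direct the other legs toward the closing leg. The \emph{index} of a station is the number of legs before it, counted from its own end of the tour.

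The algorithm computes a list $\Theta_{g,i}(A)$ for every node $A$, generation $g$, and index $i\le\pl$, without knowing the tours. Put $\Theta_{g,0}(A)=\{0,Q\}$. Let $\Sigma$ be the set of signed sums of $O(\lambda)$ round numbers that are at most $2Q$. For a short leaf $\Lambda$, let $L_g(\Lambda)$ be the set of signed sums of $O_\eta(1)$ numbers, each of which is $Q$, or an element of $\Sigma$, or the size of a union of cells of $\Lambda$, or an element of some $\Theta_{g',i}(A)$ with $g'<g$ and $A$ an ancestor of $\Lambda$. For $i\ge1$ put
\[V_{g,i}(\Lambda)=[0,Q]\cap\Big(\bigcup_{A\text{ ancestor of }\Lambda}\Theta_{g,i-1}(A)+\Sigma+L_g(\Lambda)\Big).\]
Let $n_A$ be the number of leaves below $A$, and put $c_A=\lfloor n_A/\log^2n\rfloor$. Sort by $v$ all pairs $(\Lambda,v)$ with $\Lambda$ a short leaf below $A$ and $v\in V_{g,i}(\Lambda)$. Let $\Theta_{g,i}(A)$ consist of $0$, $Q$, and the value of every $(c_A+1)$-th pair.

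At most $c_A$ pairs have values strictly between two consecutive elements of this list. Its size is at most $2+\log^2n\cdot\max_\Lambda|V_{g,i}(\Lambda)|$. So each increase of $i$ multiplies the size bound by $2^{\pl}\max_\Lambda|L_g(\Lambda)|$, and each generation multiplies its logarithm by $\pl$. There are $O(1/\eta)$ generations, so all lists have size $2^{\pl}$.

We now define new shares $\hat y_e$, and a \emph{reading} $\theta(s)\in\Theta_{g,i}(A)$ for each station $s$ of generation $g$ and index $i$ at node $A$. Edges outside the forest keep their shares. We proceed by increasing generation and maintain two invariants. A reading is at most the load carried before its station, counted with the shares $y$. The parent edge $e$ of a tour has $\hat y_e\ge y_e$. Generation $g$ is processed as follows.
\begin{enumerate}
\item For an edge $e$ from a tour to a child group $\gamma$, all other shares of $\gamma$ are already defined and have not decreased. Let $\hat y_e$ be the larger of $y_e$ rounded down and $|\gamma|$ minus those other shares. Then $\hat y_e\le y_e$.

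\item Stations of index $0$ have reading $0$. For $i=1,2,\ldots$ and a station $s$ of index $i$, let $v(s)$ be the previous reading plus the soft value and the new shares of the leg that ends at $s$. This is at most the load carried before $s$. It lies in $V_{g,i}(\Lambda)$ for the leaf $\Lambda$ of that leg: unwinding rules 1 and 3 inside $\Lambda$ shows that the segment's total share is in $L_g(\Lambda)$.

Sort by $v$ the stations $s_1,s_2,\ldots$ of this generation and index at one position of a node $A$. Let $v^+(s)$ be $v(s)$ rounded up to $\Theta_{g,i}(A)$, and put $q=2Mc_A$. At most $q$ of these stations have values strictly between two consecutive list elements, so $v^+(s_j)\le v(s_{j+q})$. Put $\theta(s_{j+q})=v^+(s_j)$, and give the first $q$ stations the reading $0$.

\item For the parent edge $e$ of a tour, let $\hat y_e$ be $Q$ minus the readings at both ends of the closing leg, minus its soft value, minus the other new shares of its segment. The tour was not overloaded, so $\hat y_e\ge y_e$. For a root, the same difference is nonnegative.
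\end{enumerate}
The shares $\hat y$ are admissible.

A leg from $s$ to $s'$ starts with a hard token between $r$ and $s$ of threshold $\theta(s)$. Its \emph{target} is $v^+(s')$, or $Q-\theta(s')$ if it is a closing leg. Join the tokens of its dyadic descents and of its hard segment in order, each at the deeper node involved. Before the hard segment, use as threshold $\theta(s)$ plus the values joined so far. After it, use the target minus the values still to be joined. The hard segment receives the difference as its threshold, which is at least its total new share. By Step~3, each hard leaf has a hard service with these thresholds, at the stated extra cost.

The token arriving at $s_j$ becomes the token of station $s_{j+q}$. The last $q$ arriving tokens are closed. The first $q$ stations, and those of index $0$, receive hops from $r$. Since $\sum_Ac_A\le m\pl/\log n$, this costs $o(\OPT)$. The final token of a closing leg is joined with the token of $s'$ and closed.

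The home of a hard token built in this way is the position it has reached, so ($*$) holds. These tokens get increasing levels above all soft levels, with the level on arrival at a station determined by its index. Thus $J=\pl$ levels suffice. There are $m\pl$ hard tokens.

Let $\mathcal K(P)$ consist of all tokens whose ends are terminals of $P$ or its ancestors, and whose threshold is an element of $\Sigma$ plus a signed sum of at most three elements of the lists of $P$ and its ancestors. It has size $2^{\pl}$. It contains every token of our plan whose home is at $P$ or at an ancestor of $P$.

\medskip\noindent\emph{Step 5: few distinct tokens.}
We finish by linear grouping~\cite{FdlVL}, which was used for vehicle routing in~\cite{JS,MZ}. Plain slots and outputs of hard services take $O_\eta(1)$ distinct values per leaf, and we leave them alone. Divide the other tokens into \emph{families} with the same home, ends, level, and kind (hard or soft). Divide the soft families further by $\lfloor\log_2\theta\rfloor$, keeping all thresholds below $2^{-\lambda^2}Q$ together. Each node is home to $\pl$ families.

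Let $F=\pl$ be large. Consider a family of $N>F$ tokens, sorted by threshold, and put $s=\lceil N/F\rceil$. Divide it into consecutive blocks of size $s$, and raise each threshold to the maximum of its block. Hand the $i$-th token to the consumer of the $(i+s)$-th. The first $s$ consumers receive hops of threshold $0$. The last $s$ tokens are closed if hard, and discarded at their home if soft. Producers see only higher thresholds and consumers only lower ones. So all operations remain valid when all families are treated at once, and ($*$) is preserved.

A tour contributes $O(1)$ tokens to a soft family, so the home of a discarded token is busy and is already on our tree. The soft tokens of one level come from edge-disjoint subwalks, $O(1)$ per subwalk. Hence their distances $d(a,b)$ sum to $O(\OPT)$, and their thresholds sum to $O(|S|)$. Raising a threshold at most doubles it, or leaves it below $2^{-\lambda^2}Q$, and there are $m\plog$ tokens in all. So the soft families cost an extra $O(J/F)\OPT$. The hard families cost an extra $mD\pl/F$. Both are $O(\eta)\OPT$ for large enough $F$.

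Each family now has at most $F+1$ distinct tokens. By ($*$), a token that is used at $P$ or has nonzero surplus at $P$ has its home at one of the $O(\lambda)$ nodes that $P$ sees. The lemma follows.
\end{proof}

\subsection{The dynamic program}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize the instance, sample a layout, and compute the sets $\mathcal K(P)$. We search for a plan from the leaves up. A state at $P$ has two parts. The first is a surplus vector indexed by $\mathcal K(P)$, with $\pl$ nonzero entries whose absolute values are round and polynomially bounded. The second is the usual Steiner-tree state: the partition of $B(P)$ by the tree edges chosen so far, and the set of blocks whose components contain a marked position. Every marked position must be connected to $B(P)$. There are $2^{\pl}$ states.

A transition at $P$ chooses states for $P$ and its children, the tree edges at $P$, and $\pl$ operations on tokens of $\mathcal K(P)$, with round multiplicities. At a leaf it also chooses a service, in which the elastic slots take $\pl$ distinct values with round multiplicities. There are polynomially many choices.

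We do not require the surplus vectors to add up exactly. Instead we charge $2D$ for each unit of discrepancy. This pays for a hop that supplies a missing token, or for closing a spare one. At the root, the surplus must be zero and all marked positions must be connected to $r$. So every outcome of the program yields a plan of at most the computed cost.

Conversely, suppose the layout is good, and take the plan of Lemma~\ref{lem:structure}. Round its surpluses and multiplicities up in absolute value, leaving its requests unchanged. Each produced token counts toward the surplus of $O(\log n)$ nodes. So the total discrepancy is at most $2^{-\lambda^2}m\plog=o(m)$, and the program finds a plan of cost $(1+O(\eta))\OPT$.

Lemma~\ref{lem:realize} converts this plan into a feasible solution of cost $(1+O(\eta))\OPT$. If no plan is found, we serve each client separately. Lemma~\ref{lem:norm} completes the proof.
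\end{proof}

\section{Conclusion}\label{sec:conclusion}

{\sc Capacitated Vehicle Routing} with arbitrary capacity has a randomized PTAS on every proper minor-closed class. We have not obtained an \emph{efficient} PTAS: the degree of our polynomial depends on $\ep$. The main obstacle is Lemma~\ref{lem:leaf}, which spends $\Theta_\eta(\log n)$ bits per separator. We also leave open a deterministic version, and the case of polynomially bounded indivisible demands, to which our rounding of shares does not apply.

\end{document}
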